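\documentclass[leqno,twoside,11pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\numberwithin{equation}{section}

\begin{document}
\title[The Euler--Navier--Stokes interface problem]
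{Global solutions with vorticity for the two-dimensional
Euler--Navier--Stokes interface problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global in time existence and uniqueness for an ideal and a
viscous incompressible fluid separated by a capillary interface in two
dimensions, for data with small energy and arbitrary bounded vorticity.
We also prove an unconditional form of Arnold's first stability theorem
for shear flows bounded by such an interface. The stability threshold is
sharp for vortex sheets and Couette flows.
\end{abstract}

\maketitle

\section{Introduction and the main results.}

Many two-fluid flows are modelled by keeping the viscosity of one fluid
and neglecting that of the other. Wind over a viscous liquid is the
classical instance, and its linear theory is well developed
\cite{Mi, RM}. The nonlinear theory meets a basic obstacle. In the ideal
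fluid the vorticity is only transported: it does not decay, and its
gradient may grow without bound. In a fixed planar domain this does not
prevent global existence \cite{Yu}. When the boundary is free, global
existence with general vorticity is a well-known open problem, even for
small data (see \cite{SSW} for a recent account). We solve this problem
in the case when the fluid on the other side of the boundary is viscous.

\medskip

\subsection{The model and the main results.}

Let $\T=\R/2\pi\mathbb{Z}$. The interface is the graph $S^\eta$ of a
function $\eta(t,\cdot)$ on $\T$ with mean zero. It divides a channel into:
$$\Omega_-^\eta=\{-h_-<y<\eta(t,x)\},\qquad
\Omega_+^\eta=\{\eta(t,x)<y<h_+\}.$$
The velocity $v$ of the ideal fluid and the velocity $u$ of the viscous
fluid obey:
\begin{equation}\label{main}
\left\{\begin{aligned}
&\rho_-(v_t+v\cdot\nabla v)+\nabla p=0,\quad \dv v=0
&&\mbox{in }\Omega_-^\eta,\\
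&\rho_+(u_t+u\cdot\nabla u)+\nabla q=\mu\Delta u,\quad \dv u=0
&&\mbox{in }\Omega_+^\eta,\\
&\eta_t=u\cdot N=v\cdot N &&\mbox{on }S^\eta,\\
&2\mu(\DD u)N+(p-q+\sigma\kappa-G\eta)N=0 &&\mbox{on }S^\eta,\\
&u|_{y=h_+}=0,\qquad v_2|_{y=-h_-}=0.
\end{aligned}\right.
\end{equation}
Here $N=(-\eta_x,1)$, the curvature is
$\kappa=\eta_{xx}(1+\eta_x^2)^{-3/2}$, and $\DD u$ is the symmetric
gradient. The constants $h_\pm,\rho_\pm,\mu,\sigma$ are positive. The
hydrostatic pressures have been subtracted, and $G\in\R$ is the
acceleration of gravity multiplied by $\rho_--\rho_+$. Gravity may have
either sign, so either fluid may be physically on top.

We write $\omega=\curl v$. The initial data $(\eta_0,u_0,v_0)$ are always
assumed to be \emph{admissible}: $\eta_0$ has mean zero, the fields
$u_0,v_0$ are divergence free and satisfy the conditions on the walls,
and $u_0\cdot N=v_0\cdot N$ on $S^{\eta_0}$. Their size is measured by an
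arbitrary constant $M$ such that:
\begin{equation}\label{size}
\|\eta_0\|_{H^3}+\|u_0\|_{H^2}+\|v_0\|_{H^1}+\|\omega_0\|_{L^\infty}\leq M.
\end{equation}

Every shear flow $\eta=0$, $u=0$, $v=v_*=(U(y),0)$ is a steady solution,
with vorticity $\omega_*=-U'$. We take $U$ smooth in a neighborhood of
$[-h_-,0]$ and define the distance:
\begin{equation}\label{dist}
\cD(t)=\|\eta\|_{H^1(\T)}+\|u\|_{L^2(\Omega^\eta_+)}
+\|v-v_*\|_{L^2(\Omega^\eta_-)}.
\end{equation}
By \emph{regular} solutions we mean the strong solutions with bounded
$\omega$ that are defined in subsection \ref{notation}.

\begin{theorem}\label{th1}
Let $U=0$ and $\sigma+G>0$. Assume (\ref{size}), and assume that $\cD(0)$
is sufficiently small in terms of $M$. Then (\ref{main}) has a unique
global in time regular solution. For all $t\geq0$:
$$\cD(t)\leq C\cD(0),\qquad
\|\eta(t)\|_{H^3}+\|u(t)\|_{H^1}\leq C_M,\qquad
\|\omega(t)\|_{L^\infty}=\|\omega_0\|_{L^\infty}.$$
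\end{theorem}

The vorticity in Theorem \ref{th1} need not be small or continuous, and
it may reach the interface. The next result concerns flows with large
energy. The numbers $m_k$ are defined in (\ref{mk}) below. They depend
neither on $\mu$ nor on $h_+$.

\begin{theorem}\label{th2}
Let $U$ be as in subsection \ref{shear}.
\begin{itemize}
\item[(i)] Let $m_k>0$ for all $k\geq1$. Assume (\ref{size}), and assume
that $\cD_0=\cD(0)+\|\omega_0-\omega_*\|_{L^1}$ is sufficiently small in
terms of $M$. Then (\ref{main}) has a unique global in time regular
solution. It satisfies the last two assertions displayed in Theorem
\ref{th1}, and:
$$\sup_{t\geq0}\cD(t)^2\leq C\cD_0.$$
\item[(ii)] Let $U$ be affine, let $m_k\neq0$ for all $k\geq1$, and let
$m_k<0$ for some $k$. Then there are $\epsilon_1,M>0$ and smooth data
satisfying (\ref{size}), with $\cD_0$ arbitrarily small, whose solutions
reach $\cD(t)=\epsilon_1$ in finite time.
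\end{itemize}
\end{theorem}

The viscous fluid and the interface come to rest, while the ideal fluid
may create small scales forever:

\begin{theorem}\label{th3}
The solutions in Theorem \ref{th1} and Theorem \ref{th2} (i) have the
following properties.
\begin{itemize}
\item[(i)] $\|u(t)\|_{L^2}+\|\eta_t(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\item[(ii)] If $\omega_0$ is Lipschitz, then
$\|\nabla\omega(t)\|_{L^\infty}\leq\exp(Ce^{Ct})$ for all $t\geq0$, with
$C$ depending on the data.
\item[(iii)] Let $U(0)\neq U(-h_-)$, let $\cD_0$ be small enough, and let
$\omega_0$ be Lipschitz. Suppose that two arcs join $\{y=-h_-\}$ to
$S^{\eta_0}$, with $\omega_0\leq a$ on the first and $\omega_0\geq b>a$ on
the second. Then
$\liminf_{t\to\infty}t^{-1}\|\nabla\omega(t)\|_{L^\infty}>0$.
\end{itemize}
\end{theorem}

\medskip

Part (iii) applies to arbitrarily small smooth perturbations of a Couette
flow. Hence a global argument cannot rest on uniform bounds for the
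derivatives of $\omega$. Ours uses only the energy and the transport of
$\omega$, together with two cancellations.

The first cancellation concerns the part of the pressure $p$ that is
driven by $\eta_{tt}$. This part is of top order and it is not small.
However, the two fluids do opposite work on the interface, so it can be
moved into the kinetic energy of the viscous fluid. This gives the maximal
regularity estimate of section \ref{seclin}. The second cancellation,
displayed in (\ref{symm}), concerns the rest of $p$. It shows that this
part depends on the velocity in a log-Lipschitz way from $L^2$ to $H^1$,
with no loss of a derivative. It also shows that bounded vorticity gives
this part a trace in $H^{3/2}$, which is enough to keep $\eta$ in $H^3$.

In sections \ref{secex} and \ref{secun} we deduce a continuation
principle: near any shear flow, the solution exists and is unique as long
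as it remains close to that flow in the energy norm. The three theorems
follow from it in sections \ref{secgl} and \ref{seclong}.

\medskip

\subsection{The shear flows.}\label{shear}
Let $\Psi_*(y)=-\int_0^yU$ be the stream function, so that
$\omega_*=\Psi_*''$. In Theorem \ref{th2} we assume Arnold's condition:
\begin{equation}\label{arnold}
\omega_*=\gamma(\Psi_*)\ \mbox{ near }[-h_-,0],\quad
\mbox{ with }\gamma\in C^\infty(\R),\ \gamma'\geq0.
\end{equation}
It holds for all affine profiles, and for all profiles with $UU''>0$. For
$k\in\mathbb{Z}$, let $\varphi_k$ solve:
$$\varphi_k''=\big(k^2+\gamma'(\Psi_*)\big)\varphi_k,\qquad
\varphi_k(-h_-)=0,\quad\varphi_k(0)=1,$$
and set:
\begin{equation}\label{mk}
m_k=\sigma k^2+G-\rho_-\big(U(0)^2\varphi_k'(0)-U(0)U'(0)\big).
\end{equation}
For affine $U$ and $k\neq0$ we have $\varphi_k'(0)=k\coth(kh_-)$. Thus a
flat vortex sheet, where $U$ is constant, is stable when
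$\rho_-U^2k\coth(kh_-)<\sigma k^2+G$ for all $k\geq1$.

The numbers $m_k$ are the Fourier symbol of a second variation. Let
$\Gamma$ be a primitive of $\gamma$, and define the potential energy:
$$\cP(\eta)=\int_\T\sigma\big(\sqrt{1+\eta_x^2}-1\big)+\frac G2\eta^2\dd x.$$
The proof of the next statement is given in the Appendix.

\begin{proposition}\label{prop}
Assume (\ref{arnold}), and let $\eta=\sum_{k\neq0}\hat\eta(k)e^{ikx}$ be
small in $H^2$. There is a function $\zeta_\eta$ on $\Omega^\eta_-$, equal
to $0$ on $S^\eta$ and to $\Psi_*(-h_-)$ on $\{y=-h_-\}$, such that
$\|\zeta_\eta-\Psi_*\|_{H^1\cap L^\infty}\leq C\|\eta\|_{H^1}$ and such
that
$I(\eta)=\int_{\Omega_-^\eta}\frac12|\nabla\zeta_\eta|^2+\Gamma(\zeta_\eta)$
satisfies:
\begin{equation}\label{second}
\cP(\eta)-\rho_-\big(I(\eta)-I(0)\big)=\pi\sum_{k\neq0}m_k|\hat\eta(k)|^2
+O\big(\|\eta\|_{H^2}\|\eta\|_{H^1}^2\big).
\end{equation}
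\end{proposition}

\medskip

\subsection{Background and relation to previous works.}
When all the fluids are viscous, small solutions are global and decay.
This goes back to Beale \cite{Be} for one fluid; for two fluids see
\cite{WTK}. Those proofs use dissipation in the whole fluid region. In the
inviscid resistive MHD problem solved in \cite{WX}, the vorticity is
damped by the magnetic field. Nothing damps $\omega$ in (\ref{main}).

For ideal fluids with vorticity and surface tension, the local theory is
established for one and for two phases \cite{CS, CCS, SZ}. Global
two-dimensional water waves have been constructed from small localized
irrotational data \cite{IP, AD}, and recently with a pair of point
vortices that moves away from the surface \cite{SSW}. Long but finite
lifespans are known for constant vorticity \cite{IT, BMM} and, in three
dimensions, for small vorticity \cite{GP}. For an ideal fluid under an
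elastic plate, see \cite{KT} for local solutions with vorticity and
\cite{WY} for global potential flows.

Because a global theory is missing, several results on rotational free
surface flows hold only as long as the solution exists, or as long as it
stays small in a strong norm. This is the case for the double exponential
growth of $\nabla\omega$ in \cite{HLY, Tu}, for the stability theory in
\cite{BB} (see also the formal stability results in \cite{CSt}), and for
the stabilization by a surface pressure in \cite{DZ}. Our theorems carry
no such proviso. We know of no earlier global existence theorem for an
ideal fluid with general, undamped vorticity and a deformable free
boundary. We stress that our constants degenerate as $\mu\to0$. The
problem with a vacuum or a second ideal fluid in $\Omega_+^\eta$ remains
open.

\smallskip

Several ingredients are taken from elsewhere. The flattening map and the
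unknown $w$ below are those of \cite{Be}. Treating the pressure of an
ideal fluid as an added mass is standard in fluid-structure interaction
\cite{CGN}. In Lemma \ref{lemlin} we test with a time derivative and move
a term with too many time derivatives into the energy, as is done for a
hyperbolic-parabolic system in \cite[Lemma 2.2]{LM}. The Euler equations
in a prescribed smooth moving domain were solved in \cite{Ko, HH}. The
uniqueness argument adapts that of Yudovich \cite{Yu}, and the convergence
of the iteration follows the treatment of log-Lipschitz equations in
\cite{Ch}. In section \ref{secgl} we use Arnold's method \cite{Ar}, with
a supporting functional in the manner of \cite{WG}. At the linear level,
thresholds of the type $m_k>0$ go back to Miles \cite{Mi}. Theorem
\ref{th2} (ii) is an instance of the Kelvin--Tait--Chetaev principle, and
Theorem \ref{th3} (iii) uses the winding argument of \cite{Na}.

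\medskip

\subsection{Notation.}\label{notation}
We write $\|\cdot\|_r$ for the spatial $L^r$ norm, $L^pH^s$ for
$L^p(0,T;H^s)$, and $\Lambda=(1-\partial_x^2)^{1/2}$. Further,
$a^\perp=(-a_2,a_1)$ and $\curl v=\partial_1v_2-\partial_2v_1$. Constants
$C$ may depend on the parameters of (\ref{main}) and on $U$. Constants
$C_M$ may also depend on $M$. Given two states, one of them primed,
$\delta a=a-a'$ is the difference of the two values of a quantity $a$.

Let $\Omega_\pm=\Omega^0_\pm$ and $\Sigma=S^0$, with coordinates $(x,z)$.
Fix $\chi_0\in C_c^\infty(-h_-,h_+)$ equal to $1$ near $0$, and define:
$$\theta=\chi_0(z)\sum_ke^{-|k||z|}\hat\eta(k)e^{ikx},\qquad
\Phi(x,z)=(x,z+\theta),$$
$$F=\nabla\Phi,\qquad J=\det F=1+\theta_z,\qquad A=JF^{-1}F^{-T}.$$
Then $\|\theta\|_{H^{s+1/2}(\Omega_\pm)}\leq C\|\eta\|_{H^s}$ for
$s\geq-\frac12$. If $\|\nabla\theta\|_\infty<1$, then $\Phi$ is a
diffeomorphism of $\Omega_\pm$ onto $\Omega_\pm^\eta$, and we use the
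unknowns:
\begin{equation}\label{unk}
w=JF^{-1}(u\circ\Phi)\ \mbox{ in }\Omega_+,\qquad
W=F^{-1}(v\circ\Phi-\theta_te_2)\ \mbox{ in }\Omega_-.
\end{equation}
The field $w$ satisfies $w_2=\eta_t$ on $\Sigma$ and takes values in:
$$\cV=\{\phi\in H^1(\Omega_+,\R^2);\ \dv\phi=0,\ \phi|_{z=h_+}=0\}.$$
For $\phi\in\cV$, the trace $\phi_2|_\Sigma$ has mean zero and
$\|\phi_2\|_{H^{-1/2}(\Sigma)}\leq C\|\phi\|_2$.

For $0\leq s\leq1$, let $X^s(0,T)$ be the space of pairs $Z=(w,\eta)$ with
$w(t)\in\cV$, $\int_\T\eta=0$, $\eta_t=w_2|_\Sigma$, and with finite norm:
$$\|Z\|^2_{X^s(0,T)}=\int_0^T\|\Lambda^sw\|_{H^2}^2+\|\Lambda^sw_t\|_2^2
+\|\eta\|_{H^{5/2+s}}^2\dd t.$$
We have $\|Z\|_{X^s}\leq\|Z\|_{X^0}^{1-s}\|Z\|_{X^1}^s$. If $Z(0)=0$ and
$T\leq1$, then $Z$ extends to $(0,1)$ with its norms multiplied by at most
a constant independent of $T$. Indeed, extend $Z$ by zero to $t<0$ and
put, for $\tau>0$:
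\begin{equation}\label{refl}
\begin{split}
\eta(T+\tau)&=3\eta(T-\tau)-2\eta(T-2\tau),\\
w(T+\tau)&=-3w(T-\tau)+4w(T-2\tau).
\end{split}
\end{equation}
Both in this case and when $T=1$, the trace theorems give:
\begin{equation}\label{emb}
\begin{split}
&\|\eta_t\|_{L^2H^{3/2+s}}+\|\eta_{tt}\|_{L^2H^{-1/2+s}}\\
&\quad+\sup_t\big(\|\Lambda^sw\|_{H^1}+\|\eta\|_{H^{2+s}}
+\|\eta_t\|_{H^{1/2+s}}\big)\leq C\|Z\|_{X^s(0,T)}.
\end{split}
\end{equation}

A solution of (\ref{main}) is \emph{regular} on $[0,T]$ if
$\|\nabla\theta\|_\infty<1$ there, and:
$$Z\in X^1(0,T),\quad v\circ\Phi\in L^\infty H^1\cap H^1L^2,\quad
\omega\in L^\infty,\quad p\circ\Phi,\ q\circ\Phi\in L^2H^1.$$
A global solution is regular if this holds for every $T$. Uniqueness is
understood up to adding the same function of time to $p$ and $q$.

\section{The a priori estimate for the coupled linear system.}\label{seclin}

Let $\cN$ be the Fourier multiplier $|k|\tanh(h_-|k|)$, acting on
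functions of mean zero. We consider, for $Z\in X^0(0,T)$:
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\rho_+w_t-\mu\Delta w+\nabla q=f&&\mbox{in }\Omega_+,\\
&\partial_zw_1+\partial_xw_2=g_1&&\mbox{on }\Sigma,\\
&2\mu\partial_zw_2-q-\rho_-\cN^{-1}\eta_{tt}+\sigma\eta_{xx}=g_2
&&\mbox{on }\Sigma.
\end{aligned}\right.
\end{equation}
Let $B(0,T)$ consist of the restrictions to $(0,T)$ of the functions in
$H^{1/4}(\R;L^2(\T))\cap L^2(\R;H^{1/2}(\T))$, with the quotient norm. The
space of right hand sides is:
$$\cY(0,T)=L^2\big(0,T;L^2(\Omega_+)\big)\times B(0,T)\times
L^2\big(0,T;H^{1/2}(\T)\big).$$

\begin{lemma}\label{lemlin}
Let $T\leq1$, $(f,g_1,g_2)\in\cY(0,T)$, $w_0\in\cV$, and let
$\eta_0\in H^2$ have mean zero. Then (\ref{lin}) has a unique solution
$Z\in X^0(0,T)$, $q\in L^2H^1$ with $Z(0)=(w_0,\eta_0)$. For $s=0,1$, with
$C$ independent of $T$:
\begin{equation}\label{maxreg}
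\|Z\|_{X^s(0,T)}\leq C\big(\|\Lambda^sw_0\|_{H^1}+\|\eta_0\|_{H^{2+s}}
+\|\Lambda^s(f,g_1,g_2)\|_{\cY(0,T)}\big).
\end{equation}
\end{lemma}

\begin{proof}
{\bf 1.} Since $\Lambda$ commutes with (\ref{lin}), we may take $s=0$. We
first remove $g_1$. Extend it to $t\in\R$, let $(\tau,k)$ be the variables
dual to $(t,x)$, and put:
$$\hat\psi(\tau,k,z)=\tfrac12z^2\chi_0(z)e^{-\lambda z}\hat g_1(\tau,k),
\qquad\lambda=(1+k^2+|\tau|)^{1/2}.$$
For $j\leq3$ we have
$\lambda^{6-2j}\int_0^{h_+}|\partial_z^j\hat\psi|^2\dd z\leq C\lambda|\hat g_1|^2$.
Hence $w^\flat=(\psi_z,-\psi_x)$ is bounded in $L^2H^2\cap H^1L^2$, on the
whole time axis, by $C\|g_1\|_B$. The same bound holds for $w^\flat(0)$ in
$\cV$. On $\Sigma$ we have $w^\flat=0$ and $\partial_zw^\flat=(g_1,0)$.
Subtracting $w^\flat$ from $w$, we may assume that $g_1=0$.

\medskip

{\bf 2.} Define:
\begin{equation*}
\begin{split}
(w,\phi)_\rho&=\rho_+\int_{\Omega_+}w\cdot\phi
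+\rho_-\int_\Sigma\phi_2\,\cN^{-1}w_2,\\
a(w,\phi)&=2\mu\int_{\Omega_+}\DD w:\DD\phi,\qquad
\ell(\phi)=\int_{\Omega_+}f\cdot\phi-\int_\Sigma g_2\phi_2.
\end{split}
\end{equation*}
On $\cV$, the quantity $(\phi,\phi)_\rho$ is comparable to
$\|\phi\|_2^2$. By Korn's inequality, $a(\phi,\phi)$ is comparable to
$\|\phi\|_{H^1}^2$. Moreover
$|\ell(\phi)|\leq C(\|f\|_2+\|g_2\|_{H^{1/2}})\|\phi\|_2$. Since
$\eta_{tt}=\partial_tw_2$ on $\Sigma$, every solution satisfies:
\begin{equation}\label{weak}
(w_t,\phi)_\rho+a(w,\phi)+\sigma\int_\Sigma\eta_x\partial_x\phi_2
=\ell(\phi)\qquad\forall\phi\in\cV.
\end{equation}
The choice $\phi=w$ gives uniqueness.

We solve (\ref{weak}), together with $\eta_t=w_2$, by Galerkin's method,
separately for each pair $\pm k$ of Fourier modes. Then $\Lambda^2w$ and
$w_t$ are admissible test functions. The first one gives:
$$\frac12\ddt\Big((\Lambda w,\Lambda w)_\rho
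+\sigma\|\Lambda\eta_x\|_2^2\Big)+a(\Lambda w,\Lambda w)=\ell(\Lambda^2w).$$
As $\|\Lambda^2w\|_2\leq\|\Lambda w\|_{H^1}$, this bounds $\eta$ in
$L^\infty H^2$ and $\Lambda w$ in $L^2H^1$ by the right hand side of
(\ref{maxreg}). The second test function produces the term
$\sigma\int\eta_x\eta_{xtt}$, which we write as a correction to the energy:
$$(w_t,w_t)_\rho+\ddt\Big(\frac12a(w,w)+\sigma\int_\T\eta_x\eta_{xt}\Big)
=\sigma\|\eta_{xt}\|_2^2+\ell(w_t).$$
Here $\|\eta_{xt}\|_2\leq C\|\Lambda w\|_{H^1}$ and
$|\int\eta_x\eta_{xt}|\leq C\|\eta\|_{H^2}\|w\|_{H^1}$. Thus $w_t$ is
bounded in $L^2L^2$. We pass to the limit and sum over the modes.

\medskip

{\bf 3.} Compactly supported test fields and de Rham's theorem provide $q$
solving the first equation in (\ref{lin}). We have:
$$\nabla q_x=\partial_x(f-\rho_+w_t)+\mu\Delta w_x\in L^2H^{-1}.$$
Since $q_x$ has mean zero, Ne\v cas' inequality
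$\|q_x\|_2\leq C\|\nabla q_x\|_{H^{-1}}$ \cite[Chapter IV]{BF} bounds $q_x$
in $L^2L^2$. The first component of the equation now bounds
$\partial_z^2w_1$, while $\partial_z^2w_2=-\partial_x\partial_zw_1$.
Therefore $w$ is bounded in $L^2H^2$ and $\nabla q$ in $L^2L^2$.
Integration by parts in (\ref{weak}) gives both boundary conditions, after
a function of time is added to $q$. The last condition then bounds
$\eta_{xx}$ in $L^2H^{1/2}$.
\end{proof}

\section{The inviscid layer.}\label{seceu}

We denote the circulation along the bottom by $c=\int_\T v_1(x,-h_-)\dd x$.
If $\zeta\in H^1(\Omega^\eta_-)$ vanishes on $S^\eta$ and equals a
constant $\zeta_b$ on the bottom, then:
\begin{equation}\label{green}
\int_{\Omega^\eta_-}v\cdot\nabla^\perp\zeta
=-\int_{\Omega^\eta_-}\omega\zeta+c\,\zeta_b.
\end{equation}

\begin{lemma}\label{lembs}
Let $\|\eta\|_{C^{2,1/3}}$ be small. Given
$\omega\in L^\infty(\Omega^\eta_-)$, $c\in\R$, and $\nu\in H^{3/2}(\T)$ of
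mean zero, there is a unique divergence free $v\in H^1(\Omega_-^\eta)$ with
vorticity $\omega$ and circulation $c$, tangent to the bottom and with
$v\cdot N=\nu$ on $S^\eta$. For $r\geq2$ and $0<\alpha\leq\frac13$:
\begin{equation*}
\begin{split}
\|v\|_{W^{1,4}}&\leq C\big(\|\omega\|_\infty+|c|+\|\nu\|_{H^1}\big),\\
\|v\|_{W^{1,r}}&\leq Cr\big(\|\omega\|_\infty+|c|+\|\nu\|_{H^{3/2}}\big),\\
\|v\|_{C^{1,\alpha}}&\leq C_\alpha\big(\|\omega\|_{C^\alpha}+|c|
+\|\nu\|_{H^{5/2}}\big).
\end{split}
\end{equation*}
\end{lemma}

\begin{proof}
Uniqueness follows from (\ref{green}), applied to the difference of two
solutions and to its stream function.

Let $\Theta_2$ be harmonic in $\Omega_-^\eta$, zero on $S^\eta$ and
constant on the bottom, with $\int_\T\partial_y\Theta_2(x,-h_-)\dd x=2\pi$.
Choose $\Theta_1$ so that $\Theta_1+i\Theta_2$ is holomorphic and
$\Theta_1(0,-h_-)=0$. By the Schauder estimates,
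$\Theta=(\Theta_1,\Theta_2)$ is close to the identity in $C^{2,1/3}$. It
is thus a conformal map onto a flat periodic strip.

We look for $v=\nabla^\perp(\Psi\circ\Theta)$, with $\Psi$ a sum of three
functions on the strip. The first has zero boundary values and Laplacian
$(\omega/\det\nabla\Theta)\circ\Theta^{-1}$. By odd reflection and the
Calder\'on--Zygmund inequality, whose constant is $O(r)$, its $W^{2,r}$
norm is at most $Cr\|\omega\|_\infty$.

The second function is harmonic, vanishes on the bottom, and equals
$(\partial_x^{-1}\nu)\circ\Theta^{-1}$ on the top. By the chain rule, this
boundary value is bounded in $H^2$ by $C\|\nu\|_{H^1}$, and in
$H^{5/2}+C^{2,1/3}$ by $C\|\nu\|_{H^{3/2}}$. Its extension is accordingly
bounded in $H^{5/2}\subset W^{2,4}$ and in $H^3+C^{2,1/3}$. The latter
space embeds in $W^{2,r}$ with norm $O(\sqrt r)$.

The third function is linear and it adjusts the circulation. The H\"older
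bound follows from the same decomposition and the Schauder estimates.
\end{proof}

In the rest of this section the motion of the interface is prescribed by a
pair $Z$, and we assume that:
\begin{equation}\label{stand}
\|Z\|_{X^{5/6}(0,1)}\leq\iota_0,\qquad\|Z\|_{X^1(0,1)}\leq K,\qquad
\|\omega\|_\infty+|c|\leq M.
\end{equation}
Here $M\geq1$, and $\iota_0$ is a small constant independent of $M$ and
$K$. By (\ref{emb}), $\eta$ is small in $H^{17/6}\subset C^{2,1/3}$, and
$\eta_t$ is small in $H^{4/3}$. So $\|\nabla\theta\|_{W^{1,\infty}}$ and
$\|\theta_t\|_{W^{1,4}}$ are small. Lemma \ref{lembs} with $\nu=\eta_t$
gives, uniformly in time:
\begin{equation}\label{Wb}
\|W\|_{W^{1,4}}\leq CM,\qquad
\|W\|_{W^{1,r}}+\|\nabla\theta_t\|_r\leq Cr(M+K).
\end{equation}
It is important that the first bound does not involve $K$. By (\ref{unk}):
\begin{equation}\label{cont}
J_t+\dv(JW)=0\ \mbox{ in }\Omega_-,\qquad
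W_2=0\ \mbox{ on }\partial\Omega_-.
\end{equation}

By an \emph{Euler flow under $Z$} we mean a solution $(v,p)$ of the first
line in (\ref{main}), tangent to the bottom and with $v\cdot N=\eta_t$,
which has the regularity stated in subsection \ref{notation}.

\begin{lemma}\label{lemeu}
Let $Z$, $\omega_0$ and $c$ satisfy (\ref{stand}). There is an Euler flow
under $Z$ on $[0,1]$ with initial vorticity $\omega_0$ and constant
circulation $c$. Its vorticity is transported by area preserving
homeomorphisms, which are H\"older continuous together with their inverses.
\end{lemma}

\begin{proof}
{\bf 1.} Let $\tilde\omega\in C([0,1];L^2(\Omega_-))$ satisfy
$|\tilde\omega|\leq\|\omega_0\|_\infty$. Define $v$ by Lemma \ref{lembs}
with $\omega=\tilde\omega\circ\Phi^{-1}$. By (\ref{Wb}) and (\ref{cont}),
$W$ is log-Lipschitz and tangent to $\partial\Omega_-$. Its flow $Y_t$ and
the inverse flow obey H\"older bounds independent of $\tilde\omega$, and
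$Y_t$ carries the measure $J(0)\dd x\dd z$ to $J(t)\dd x\dd z$.

Consider the map $\tilde\omega\mapsto\omega_0\circ\Phi(0)\circ Y_t^{-1}$.
Convergence of $\tilde\omega$ in $C([0,1];L^2)$ implies convergence of $W$
in $L^2$, hence uniform convergence of $W$ by (\ref{Wb}), and hence
uniform convergence of $Y_t^{\pm1}$ by Osgood's lemma. The Jacobians being
bounded above and below, uniform convergence of $Y_t^{-1}$ implies
convergence of the image in $C([0,1];L^2)$. So the map is continuous, and
it is compact by the Arzel\`a--Ascoli theorem. Schauder's theorem gives a
fixed point. It satisfies:
\begin{equation}\label{transp}
\ddt\int_{\Omega_-}J\tilde\omega\zeta
=\int_{\Omega_-}J\tilde\omega\,W\cdot\nabla\zeta
\qquad\forall\zeta\in C^1(\overline{\Omega}_-).
\end{equation}

\medskip

{\bf 2.} It remains to find the pressure. Put $\tilde v=v\circ\Phi$ and:
$$\beta=F^T\tilde v,\qquad
\beta_1(t)=\beta(0)-\int_0^tJ\tilde\omega\,W^\perp\dd\tau,$$
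so that $\curl\beta=J\tilde\omega$. By (\ref{green}) and (\ref{transp}),
$\beta-\beta_1$ is orthogonal to $\nabla^\perp\zeta$ whenever $\zeta$
vanishes on $\Sigma$ and is constant on the bottom. Thus
$\beta=\beta_1+\nabla\phi$ with $\phi(t)\in H^1(\Omega_-)$. The field
$A\beta$ is divergence free, and so:
$$\int_{\Omega_-}A(\beta_1+\nabla\phi)\cdot\nabla\zeta
=\int_\Sigma\eta_t\zeta\qquad\forall\zeta\in H^1(\Omega_-).$$
We know that $\partial_t\beta_1$ and $A_t\beta$ belong to $L^2L^2$, and
that $\eta_{tt}\in L^2H^{-1/2}$. Difference quotients in time then give
$\nabla\phi\in H^1L^2$, and therefore $\tilde v\in H^1L^2$. Finally, the
relation $\tilde v=\Phi_t+FW$ implies:
$$F^T(\partial_t+W\cdot\nabla)\tilde v=\beta_t+(\curl\beta)W^\perp
+\nabla\big(\beta\cdot W-\tfrac12|\tilde v|^2\big).$$
The Euler equations follow, with
$p\circ\Phi=-\rho_-(\phi_t+\beta\cdot W-\frac12|\tilde v|^2)$.
\end{proof}

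When working in $\Omega_\pm$ we write $p,q$ for $p\circ\Phi$, $q\circ\Phi$.
All the pressures in $\Omega_-$ are normalised to have mean zero on
$\Sigma$. Every Euler flow under $Z$ has $W\in H^1L^2$. Inserting
$v\circ\Phi=\theta_te_2+FW$ in the Euler equations, we get:
\begin{equation}\label{Weq}
J(W_t+W\cdot\nabla W)+\big(\theta_{tt}+2W\cdot\nabla\theta_t
+\nabla^2\theta:W\otimes W\big)e_2+\frac1{\rho_-}A\nabla p=0.
\end{equation}
By (\ref{cont}), the first term equals $(JW)_t+\dv(JW\otimes W)$. The
field $JW+\theta_te_2$ is divergence free, with normal trace $\eta_t$ on
$\Sigma$ and $0$ on the bottom. Testing (\ref{Weq}) with $\nabla\zeta$, we
see that $p=p^a+p^c$, where for all $\zeta\in H^1(\Omega_-)$:
\begin{equation}\label{pa}
\int_{\Omega_-}A\nabla p^a\cdot\nabla\zeta=-\rho_-\int_\Sigma\eta_{tt}\zeta,
\end{equation}
\begin{equation}\label{pc}
\begin{split}
\int_{\Omega_-}A\nabla p^c\cdot\nabla\zeta=
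&-\rho_-\int_{\Omega_-}\dv(JW\otimes W)\cdot\nabla\zeta\\
&-\rho_-\int_{\Omega_-}\big(2W\cdot\nabla\theta_t
+\nabla^2\theta:W\otimes W\big)\zeta_z.
\end{split}
\end{equation}
For two flows we use the notation:
$$[\eta]=\|\eta\|_{H^2}+\|\eta_t\|_{H^{1/2}},\qquad
R=1+|\nabla W|+|\nabla W'|+|\nabla\theta_t|.$$

\begin{lemma}\label{lemp}
Consider Euler flows under $Z$ and under $Z'$, both satisfying
(\ref{stand}). At almost every time, with $C_M$ independent of $K$:
\begin{equation}\label{pest}
\|p^c\|_{H^1}+\|R\|_4\leq C_M,\qquad
\|\delta p^c\|_{H^1}\leq C_M\big([\delta\eta]+\|R\,\delta W\|_2\big).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from (\ref{pc}) and the first bound in (\ref{Wb}).
For the second one, we subtract the two versions of (\ref{pc}). Note that:
$$\|\nabla\delta\theta\|_\infty+\|\nabla^2\delta\theta\|_2
+\|\nabla\delta\theta_t\|_2\leq C[\delta\eta].$$
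Hence $(\delta A)\nabla(p^c)'$ and the difference of the last brackets in
(\ref{pc}) are bounded in $L^2$ as required.

The remaining term contains $\nabla\delta W$, which we remove by symmetry.
Put $V=JW$. Since $J'\delta W=\delta V-(\delta J)W$, we have:
$$\delta(JW_iW_j)=W_i\,\delta V_j+\delta V_i\,W'_j-(\delta J)W_iW'_j.$$
Let $\zeta$ be smooth up to the boundary. We integrate by parts, use the
symmetry of $\nabla^2\zeta$, and integrate back. There are no boundary
terms, because all the fields are tangent to $\partial\Omega_-$. The
result is:
\begin{equation}\label{symm}
\begin{split}
&\int_{\Omega_-}\delta\big(\dv(JW\otimes W)\big)\cdot\nabla\zeta\\
&\qquad=\sum_{i,j}\int_{\Omega_-}\partial_j\Big((W_i+W_i')\delta V_j
-(\delta J)W_iW'_j\Big)\partial_i\zeta.
\end{split}
\end{equation}
Now $\delta V$ is differentiated only through its divergence, which equals
$-\delta\theta_{zt}$ by (\ref{cont}). Since
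$|\delta V|\leq C_M(|\delta W|+|\delta J|)$, the right hand side of
(\ref{symm}) is bounded by
$C_M([\delta\eta]+\|R\,\delta W\|_2)\|\nabla\zeta\|_2$. By density we may
take $\zeta=\delta p^c$.
\end{proof}

\begin{lemma}\label{lemd}
Let the two flows in Lemma \ref{lemp} be defined on $[0,T]$ with $T\leq1$,
and let $\delta Z(0)=0$, $\delta W(0)=0$. Define:
\begin{equation}\label{AB}
\cA(t)=\int_0^t\|\delta W\|_2^2\dd\tau,\qquad
\cB(t)=\|\delta Z\|_{X^0(0,t)}.
\end{equation}
Then, for all $r\geq2$ and $t\leq T$, with $C$ depending on $M$ and $K$:
\begin{equation}\label{yud}
\int_0^t\|R\,\delta W\|_2^2\dd\tau\leq C\big(r^2\cA(t)+e^{-2r}\big),
\end{equation}
\begin{equation}\label{Aineq}
\cA(t)\leq C\int_0^t\cA^{1/2}\big(\cB+r\cA^{1/2}+e^{-r}\big)\dd\tau.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{Wb}), $\delta W$ is bounded and $\|R\|_r\leq C_0r$. For
$L=e^3C_0r$ we get:
$$\int_{\{R>L\}}R^2\leq L^{2-r}(C_0r)^r=L^2e^{-3r}\leq Ce^{-2r}.$$
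Splitting $\Omega_-$ into $\{R\leq L\}$ and $\{R>L\}$ gives (\ref{yud}).

Next, (\ref{pa}) implies:
$$\|\nabla\delta p^a\|_2+\|\delta\theta_{tt}\|_2\leq
C\big(\|\delta\eta_{tt}\|_{H^{-1/2}}
+\|\eta'_{tt}\|_{H^{-1/2}}[\delta\eta]\big).$$
Divide (\ref{Weq}) by $J$ and subtract the two equations. By (\ref{pest}),
the field $H=\delta W_t+W\cdot\nabla\delta W$ satisfies:
$$\|H\|_2\leq C\Big(\|\delta\eta_{tt}\|_{H^{-1/2}}
+(1+\|\eta'_{tt}\|_{H^{-1/2}})[\delta\eta]+\|R\,\delta W\|_2\Big).$$
In view of (\ref{emb}) and (\ref{yud}), the norm of $H$ in $L^2(0,t;L^2)$
is at most $C(\cB(t)+r\cA(t)^{1/2}+e^{-r})$. By (\ref{cont}),
$\ddt\int J|\delta W|^2=2\int JH\cdot\delta W$. Integrating twice in time,
we obtain (\ref{Aineq}).
\end{proof}

\section{The continuation principle: Existence of solutions.}\label{secex}

Here and in section \ref{secun}, the profile $U$ and the constant $G$ are
arbitrary. Put $W_*=(U(z),0)$ and:
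$$d(t)=\|\eta\|_{H^1}+\|w\|_2+\|W-W_*\|_2.$$
Recall that $\|\theta_t\|_2\leq C\|\eta_t\|_{H^{-1/2}}\leq C\|w\|_2$. Hence,
as long as $\|\nabla\theta\|_\infty$ is small, (\ref{unk}) yields:
\begin{equation}\label{dD}
d(t)\leq C_1\cD(t).
\end{equation}

\begin{theorem}\label{thc}
Let $M\geq1$ be large enough for $v_*$ to satisfy the last bound in
(\ref{stand}), and let $\epsilon>0$ be sufficiently small in terms of $M$.
Assume that:
\begin{equation}\label{data}
\|\eta_0\|_{H^3}+\|w_0\|_{H^2}\leq M,\qquad\|\omega_0\|_\infty+|c|\leq M,
\qquad d(0)<\epsilon.
\end{equation}
Then there are $T_*\in(0,\infty]$ and a solution of (\ref{main}), regular
on $[0,T]$ for every finite $T\leq T_*$, such that $d<\epsilon$ on
$[0,T_*)$, and $d(T_*)=\epsilon$ if $T_*<\infty$. The circulation is
constant, and the vorticity is transported as in Lemma \ref{lemeu}. On
each interval $\mathcal{I}\subset[0,T_*]$ of length at most $1$:
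\begin{equation}\label{unif}
\begin{split}
&\|Z\|_{X^1(\mathcal{I})}+\sup_{\mathcal{I}}\big(\|w\|_{H^1}
+\|\eta\|_{H^3}+\|\eta_t\|_{H^{3/2}}\big)\leq C_M,\\
&\sup_{\mathcal{I}}\|\eta\|_{H^{17/6}}\leq C_M\epsilon^{1/18}.
\end{split}
\end{equation}
Any regular solution with the same data coincides with this one on their
common interval of existence.
\end{theorem}

We first write (\ref{main}) as a perturbation of (\ref{lin}). Let $p^0$
solve (\ref{pa}) with $A=\mathrm{Id}$, so that
$p^0=-\rho_-\cN^{-1}\eta_{tt}$ on $\Sigma$. Let $n=N/|N|$ and
$\mathbf{t}=(1,\eta_x)/|N|$. With $\tilde u=u\circ\Phi=J^{-1}Fw$, define
$\cQ(Z)=(f,g_1,g_2)$ by:
\begin{equation*}
\begin{split}
f&=\rho_+w_t-\mu\Delta w
-\rho_+F^T\big(\tilde u_t+J^{-1}(w-\theta_te_2)\cdot\nabla\tilde u\big)
+\mu J^{-1}F^T\dv(A\nabla\tilde u),\\
g_1&=\partial_zw_1+\partial_xw_2-2\,\mathbf{t}\cdot(\DD u)n,\\
g_2&=2\mu\big(\partial_zw_2-n\cdot(\DD u)n\big)+\sigma(\eta_{xx}-\kappa)
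-(p^a-p^0).
\end{split}
\end{equation*}
The operator $\dv(A\nabla\cdot)$ acts componentwise. Then (\ref{main})
says exactly that $v$ is an Euler flow under $Z$, and that $Z$ solves
(\ref{lin}) with the right hand side:
\begin{equation}\label{rhs}
\cQ(Z)+\big(0,0,G\eta-p^c|_\Sigma\big).
\end{equation}

\begin{lemma}\label{lemq}
Let $Z,Z'\in X^1(0,1)$ have $X^{5/6}(0,1)$ norms at most $\iota$, where
$\iota$ is sufficiently small. Then:
\begin{equation}\label{q1}
\|\Lambda^s\cQ(Z)\|_{\cY(0,1)}\leq C\iota\|Z\|_{X^s(0,1)},\qquad s=0,1.
\end{equation}
If $t=1$, or if $t\leq1$ and $\delta Z(0)=0$, then:
\begin{equation}\label{q2}
\|\cQ(Z)-\cQ(Z')\|_{\cY(0,t)}\leq C\iota\|\delta Z\|_{X^0(0,t)}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf 1.} It suffices to prove (\ref{q2}) for $t=1$. Indeed, taking $Z'=0$
then gives (\ref{q1}) for $s=0$. Taking for $Z'$ the horizontal translates
of $Z$ bounds $\partial_x\cQ(Z)$, which gives (\ref{q1}) for $s=1$. If
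$t<1$, we redefine $Z'$ after the time $t$ by extending $\delta Z$
according to (\ref{refl}). This does not change $\cQ(Z')$ on $(0,t)$.

\medskip

{\bf 2.} Below, $P$ stands for various functions of $\nabla\theta$ which
are real analytic near $0$. Let $a$ stand for any component of
$w,\theta_t,\nabla^2\theta$, and $b$ for any component of
$\nabla w,\nabla\theta_t,\nabla^3\theta$. Then $f$ is a sum of terms of
the form:
$$P\,\nabla\theta\,w_t,\qquad P\,\nabla\theta\,\nabla^2w,\qquad
P\,a\,b,\qquad P\,a\,a\,a.$$
By (\ref{emb}) and the Sobolev embeddings, including
$\|w\|_\infty\leq C\|\Lambda^{5/6}w\|_{H^1}$, we have:
\begin{equation*}
\begin{split}
\|\nabla\theta\|_{L^\infty L^\infty}+\|a\|_{L^\infty L^4}
+\|(b,w_t,\nabla^2w)\|_{L^2L^2}&\leq C\|Z\|_{X^0},\\
\|a\|_{L^\infty L^\infty}+\|b\|_{L^2L^4}&\leq C\|Z\|_{X^{5/6}}.
\end{split}
\end{equation*}
In $\delta f$ we estimate the factor carrying the difference by the first
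line, and the other factors by either line. For instance,
$(\delta a)\,b$ is estimated in $L^\infty L^4\cdot L^2L^4$, and
$a\,\delta b$ in $L^\infty L^\infty\cdot L^2L^2$. Each term is at least
quadratic, so $\|\delta f\|_{L^2L^2}\leq C\iota\|\delta Z\|_{X^0}$.

\medskip

{\bf 3.} Apart from $p^a-p^0$, the functions $g_1,g_2$ are sums of traces
of:
\begin{equation}\label{bterms}
P\,\nabla\theta\,\nabla w,\qquad P\,\nabla\theta\,\nabla^2\theta,\qquad
P\,w\,\nabla^2\theta.
\end{equation}
Let $\cM=H^{2/3}(0,1;H^{2/3}(\T))$. Multiplication by an element of $\cM$
is bounded on $H^{s_1}(0,1;H^{s_2}(\T))$ for $0\leq s_1,s_2\leq\frac23$.
This follows from the Cauchy--Schwarz inequality in the Fourier variables,
because in each variable separately:
$$\sup_\xi\int\frac{\langle\xi\rangle^{2s}\dd\xi'}
{\langle\xi-\xi'\rangle^{4/3}\langle\xi'\rangle^{2s}}<\infty
\qquad\mbox{for }0\leq s\leq\tfrac23.$$
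Thus $\cM$ is a Banach algebra which acts on $B$. We claim that, on
$\Sigma$:
\begin{equation}\label{bd}
\begin{split}
\|\nabla\theta\|_\cM+\|(w,\nabla w,\nabla^2\theta)\|_B&\leq C\|Z\|_{X^0},\\
\|(w,\nabla^2\theta)\|_\cM&\leq C\|Z\|_{X^{5/6}}.
\end{split}
\end{equation}
Extend $w$ and $\eta$ to $t\in\R$ by reflection and cut-off, and let
$\lambda$ be as in the proof of Lemma \ref{lemlin}. The inequality
$\lambda|\phi(0)|^2\leq C\int_0^{h_+}|\phi_z|^2+\lambda^2|\phi|^2\dd z$
and (\ref{emb}) show that $\|Z\|_{X^s}$ controls the $L^2$ norms in
$(\tau,k)$ of:
$$\langle k\rangle^s\lambda^{3/2}\hat w|_\Sigma,\qquad
\langle k\rangle^s\lambda^{1/2}\widehat{\nabla w}|_\Sigma,\qquad
\langle k\rangle^{3/2+s}\big(\langle k\rangle+|\tau|\big)\hat\eta.$$
Now (\ref{bd}) follows, because
$\langle\tau\rangle^{2/3}\langle k\rangle^{2/3}\leq C\langle k\rangle^{1/2}\lambda^{3/2}$
and:
$$\langle\tau\rangle^{2/3}\langle k\rangle^{11/6}
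+\langle\tau\rangle^{1/4}\langle k\rangle^2
\leq C\langle k\rangle^{3/2}\big(\langle k\rangle+|\tau|\big).$$
Expanding $P$ in a power series, we get $\|P\|_\cM\leq C$ and
$\|\delta P\|_\cM\leq C\|\delta Z\|_{X^0}$. As in Step 2, the differences
of the terms (\ref{bterms}) are then bounded in $B$ by
$C\iota\|\delta Z\|_{X^0}$.

Finally,
$\int A\nabla(p^a-p^0)\cdot\nabla\zeta=\int(\mathrm{Id}-A)\nabla p^0\cdot\nabla\zeta$
for all $\zeta\in H^1(\Omega_-)$. Consequently:
$$\|\delta(p^a-p^0)\|_{H^1}\leq C\big(\iota\|\delta\eta_{tt}\|_{H^{-1/2}}
+\|\nabla\delta\theta\|_\infty\|\eta'_{tt}\|_{H^{-1/2}}\big),$$
which gives the required bound on the trace in $L^2H^{1/2}$.
\end{proof}

\begin{lemma}\label{lemg}
Let $\cA,\cB\geq0$ be bounded and nondecreasing on $[0,T]$. Suppose that
for all $r\geq2$ they satisfy (\ref{Aineq}) and:
\begin{equation}\label{Bineq}
\cB(t)^2\leq C\Big(\int_0^t\cB^2\dd\tau+r^2\cA(t)+e^{-2r}\Big),
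\end{equation}
with constants independent of $r$. Then $\cA=\cB=0$.
\end{lemma}

\begin{proof}
Gronwall's inequality gives $\cB\leq C(r\cA^{1/2}+e^{-r})$. Then
(\ref{Aineq}) becomes $\cA(t)\leq C\int_0^t(r\cA+e^{-2r})\dd\tau$. If
$\cA=0$ on $[0,t_0]$, it follows that $\cA(t)\leq Ce^{-2r+Cr(t-t_0)}$.
Letting $r\to\infty$, we get $\cA=0$ up to the time $t_0+1/C$. Finitely
many such steps, starting from $t_0=0$, give $\cA=0$, and hence $\cB=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thc} (existence part)]
{\bf 1.} We first solve a truncated problem on $[0,1]$. For $K$ to be
chosen, let:
$$\cK=\big\{Z\in X^1(0,1);\ Z(0)=(w_0,\eta_0),\
\|Z\|_{X^0}\leq K\epsilon^{1/3},\ \|Z\|_{X^1}\leq K\big\}.$$
This set is closed in $X^0$. Its elements satisfy
$\|Z\|_{X^{5/6}}\leq\iota:=K\epsilon^{1/18}$. We will choose $\epsilon$
after $K$, so that $\iota$ is as small as needed.

Given $Z\in\cK$, take an Euler flow from Lemma \ref{lemeu}. Its initial
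velocity is $v_0$, by the uniqueness in Lemma \ref{lembs}. Fix a Lipschitz
function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$
on $[2,\infty)$, and put:
$$\cF=\chi\big(d(t)/\epsilon\big)\big(G\eta-p^c|_\Sigma\big).$$
Let $\cT Z$ solve (\ref{lin}) with the data $(w_0,\eta_0)$ and the right
hand side $\cQ(Z)+(0,0,\cF)$.

\medskip

{\bf 2.} We claim that, with $C_M$ independent of $K$ and $\epsilon$:
\begin{equation}\label{Fb}
\|\cF\|_{L^2H^{1/2}}\leq C_M\epsilon^{1/3},\qquad
\|\cF\|_{L^2H^{3/2}}\leq C_M.
\end{equation}
For the first bound, apply Lemma \ref{lemp} with the shear flow as the
primed state. For that flow $p^c=0$, so:
$$\|p^c\|_{H^1}\leq C_M\big([\eta]+\|W-W_*\|_4\big).$$
Interpolation between $L^2$ and $L^\infty$ gives
$\|W-W_*\|_4\leq C_Md^{1/2}$. Interpolation between $H^1\times H^{-1/2}$
and $H^{17/6}\times H^{4/3}$ gives $[\eta]\leq Cd^{5/11}$. Since
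$d\leq2\epsilon$ wherever $\cF\neq0$, the first bound follows.

For the second bound, apply Lemma \ref{lemp} to the flow and its
horizontal translates. Passing to the limit in the difference quotients,
we get:
$$\|\partial_xp^c\|_{H^1}\leq C_M\big([\eta_x]+\|W_x\|_4\big).$$
Here $\|W_x\|_4\leq CM$ and
$\int_0^1[\eta_x]^2\dd t\leq C\|Z\|_{X^{1/2}}^2\leq C$. This proves
(\ref{Fb}).

By (\ref{data}) and interpolation,
$\|w_0\|_{H^1}+\|\eta_0\|_{H^2}\leq C(M\epsilon)^{1/2}$. Hence
(\ref{maxreg}), (\ref{q1}) and (\ref{Fb}) imply:
$$\|\cT Z\|_{X^0}\leq(C_M+C\iota K)\epsilon^{1/3},\qquad
\|\cT Z\|_{X^1}\leq C_M+C\iota K.$$
We fix $K=2C_M$ and take $\epsilon$ small. Then $\cT$ maps $\cK$ into
itself. The set $\cK$ is not empty, as it contains the solution of
(\ref{lin}) with zero right hand side.

\medskip

{\bf 3.} In this step the constants may depend on $M$ and $\epsilon$. For
$Z,Z'\in\cK$ we have
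$|\delta d|\leq[\delta\eta]+\|\delta w\|_2+\|\delta W\|_2$. So (\ref{pest})
gives:
$$\|\delta\cF\|_{H^{1/2}}\leq
C\big([\delta\eta]+\|\delta w\|_2+\|R\,\delta W\|_2\big).$$
Use the notation (\ref{AB}). By (\ref{emb}), the first two terms on the
right are bounded at the time $t$ by $C\cB(t)$. For small $\iota$, the
bounds (\ref{maxreg}), (\ref{q2}) and (\ref{yud}) now yield:
\begin{equation}\label{contr}
\|\cT Z-\cT Z'\|_{X^0(0,t)}\leq\frac12\cB(t)
+C\Big(\int_0^t\cB^2\dd\tau+r^2\cA(t)+e^{-2r}\Big)^{1/2}.
\end{equation}
The factor $\frac12$ comes only from (\ref{maxreg}) and (\ref{q2}), whose
constants do not depend on $M$ or $\epsilon$.

Let $Z_{n+1}=\cT Z_n$ with $Z_1\in\cK$. Form the quantities (\ref{AB}) for
the pairs $(Z_n,Z_m)$, and take their upper limits as $n,m\to\infty$.
These upper limits are bounded and nondecreasing in $t$. By Fatou's lemma
and (\ref{contr}) they satisfy (\ref{Aineq}) and (\ref{Bineq}), so they
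vanish by Lemma \ref{lemg}. Thus $Z_n$ converges in $X^0$ to some
$Z\in\cK$.

For the pairs $(Z_n,Z)$ the upper limit of $\cB$ is zero. By Lemma
\ref{lemg}, so is the upper limit of $\cA$. Letting $n\to\infty$ and then
$r\to\infty$ in (\ref{contr}), we get $\cT Z=Z$.

\medskip

{\bf 4.} The function $d$ is continuous. As long as $d\leq\epsilon$, the
cut-off equals $1$, so the fixed point and its Euler flow form a regular
solution of (\ref{main}). If $d$ reaches $\epsilon$ in $[0,1]$, we let
$T_*$ be the first such time and stop. Otherwise, we observe that:
$$\int_0^1\|w\|_{H^2}^2+\|\eta\|_{H^3}^2\dd t\leq\|Z\|^2_{X^{5/6}}\leq\iota^2.$$
So there is $t_1\in[\frac12,1]$ with
$\|w(t_1)\|_{H^2}+\|\eta(t_1)\|_{H^3}\leq M$. The quantities
$\|\omega\|_\infty$ and $c$ have not changed. Hence (\ref{data}) holds at
the time $t_1$ with the same $M$ and $\epsilon$, and we restart the
construction from there. Each step advances the time by at least
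$\frac12$. The bounds (\ref{unif}) follow from (\ref{emb}) and the
definition of $\cK$.
\end{proof}

\section{The continuation principle: Uniqueness of solutions.}\label{secun}

Let $(Z,v)$ be the solution constructed above, and let $(Z',v')$ be a
regular solution on $[0,T']$ with the same data. Let $t_0$ be the largest
time up to which they agree, and suppose that $t_0<\min(T',T_*)$. Move the
origin of time to the last restarting time not exceeding $t_0$. Then, for
$T>t_0$ close to $t_0$, we have $T\leq1$, and $Z$ coincides on $[0,T]$
with an element of $\cK$.

The norm $\|\delta Z\|_{X^1(0,T)}$ tends to $0$ as $T\downarrow t_0$.
Extending $\delta Z$ by (\ref{refl}), we may therefore regard
$Z'|_{(0,T)}$ as the restriction of a pair with $X^{5/6}(0,1)$ norm at
most $2\iota$ and $X^1(0,1)$ norm at most $2K$. The vorticity and the
circulation of $v'$ are bounded, by the definition of a regular solution.
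Thus both flows satisfy (\ref{stand}), with larger $M$ and $K$, and Lemmas
\ref{lemp} and \ref{lemd} apply on $[0,T]$.

Both $Z$ and $Z'$ solve (\ref{lin}) with right hand sides of the form
(\ref{rhs}). The derivation of (\ref{contr}) applies to them without the
cut-off, and now its left hand side equals $\cB(t)$. The enlargement of
$M$ and $K$ does not affect the factor $\frac12$. So (\ref{Bineq}) holds,
and Lemma \ref{lemg} shows that the solutions agree on $[0,T]$. This
contradicts the choice of $t_0$ and completes the proof of Theorem
\ref{thc}. \qed

\section{Proof of Theorems \ref{th1} and \ref{th2} (i): Global existence.}
\label{secgl}

Assume (\ref{size}), with $\cD(0)$ small. By interpolation, $\eta_0$ is
small in $H^{17/6}$. Hence the first two bounds in (\ref{data}) hold, with
$M$ replaced by some $C_M$. We fix a small $\epsilon$ as in Theorem
\ref{thc}. By (\ref{dD}), it is enough to show that
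$\cD\leq\epsilon/(2C_1)$ on $[0,T_*)$. Then $T_*=\infty$, and the
remaining bounds follow from (\ref{unif}).

Test the momentum equations in (\ref{main}) by $v$ and $u$, respectively.
The two terms $\pm\int_\T p\,\eta_t$ cancel, and we obtain:
\begin{equation}\label{energy}
\begin{split}
&E(t)+2\mu\int_0^t\int_{\Omega_+^\eta}|\DD u|^2=E(0),\\
&E=\frac{\rho_+}2\int_{\Omega_+^\eta}|u|^2
+\frac{\rho_-}2\int_{\Omega_-^\eta}|v|^2+\cP(\eta).
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}]
By (\ref{unif}), $\|\eta_x\|_\infty$ is small. Since $\sigma+G>0$ and
$\eta$ has mean zero, $\cP(\eta)$ is comparable to $\|\eta\|^2_{H^1}$. Thus
$E$ is comparable to $\cD^2$, and (\ref{energy}) gives
$\cD(t)\leq C\cD(0)$. This is at most $\epsilon/(2C_1)$ when $\cD(0)$ is
small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2} (i)]
{\bf 1.} Fix $t<T_*$, and let $\zeta=\zeta_{\eta(t)}$ be as in Proposition
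\ref{prop}. By (\ref{green}):
\begin{equation}\label{dual}
\frac12\int_{\Omega^\eta_-}|v|^2=\frac12\|v-\nabla^\perp\zeta\|_2^2
-\int_{\Omega^\eta_-}\Big(\frac12|\nabla\zeta|^2+\omega\zeta\Big)
+c\,\Psi_*(-h_-).
\end{equation}
Let $Y:\Omega_-^{\eta_0}\to\Omega_-^{\eta(t)}$ be the flow of $v$. It
preserves area, and $\omega\circ Y=\omega_0$. Since $\Gamma$ is convex and
$\omega_*=\Gamma'(\Psi_*)$, we have in $\Omega_-^{\eta_0}$:
$$\omega_*\,\zeta\circ Y\leq\Gamma(\zeta\circ Y)+j,\qquad
\mbox{where } j=\omega_*\Psi_*-\Gamma(\Psi_*).$$
The function $\zeta$ is bounded, and $j$ is a fixed smooth function of
$y$. Therefore:
$$\int_{\Omega_-^\eta}\omega\zeta
=\int_{\Omega_-^{\eta_0}}\omega_0\,\zeta\circ Y
\leq\int_{\Omega_-^\eta}\Gamma(\zeta)+\int_{\Omega_-}j+C\cD_0.$$

Let $c_*$ and $E_*$ be the circulation and the energy of the shear flow.
Applying (\ref{green}) to $v_0-v_*$, with a fixed test function equal to
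$1$ on the bottom and to $0$ near $\Sigma$, we get $|c-c_*|\leq C\cD_0$.
For the shear flow itself, (\ref{dual}) reads:
$$E_*=\rho_-\Big(-I(0)-\int_{\Omega_-}j+c_*\Psi_*(-h_-)\Big).$$
Combining these facts, we arrive at:
\begin{equation}\label{lower}
\begin{split}
E(t)-E_*\geq{}&\frac{\rho_+}2\|u\|_2^2
+\frac{\rho_-}2\|v-\nabla^\perp\zeta\|_2^2\\
&+\cP(\eta)-\rho_-\big(I(\eta)-I(0)\big)-C\cD_0.
\end{split}
\end{equation}

\medskip

{\bf 2.} We have $0\leq\varphi_k'(0)\leq C\langle k\rangle$, as shown in
the Appendix. So the hypothesis implies $\inf_{k\neq0}m_k/k^2>0$. For
small $\epsilon$, the remainder in (\ref{second}) is absorbed, in view of
(\ref{unif}). Further,
$\|\nabla^\perp\zeta-v_*\|_2\leq C\|\eta\|_{H^1}$, and
$E(t)\leq E(0)\leq E_*+C\cD_0$. Hence (\ref{lower}) gives
$\cD(t)^2\leq C\cD_0$, which suffices when $\cD_0$ is small.
\end{proof}

\section{Proof of Theorems \ref{th3} and \ref{th2} (ii): Large times.}
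\label{seclong}

\begin{proof}[Proof of Theorem \ref{th3}]
{\bf 1.} We prove (i) for any solution in Theorem \ref{thc} with
$T_*=\infty$. The energy is bounded below, by (\ref{unif}). Korn's
inequality holds uniformly in the nearly flat domains $\Omega_+^\eta$. So
(\ref{energy}) gives:
\begin{equation}\label{diss}
\int_0^\infty\|u\|_{H^1}^2\dd t<\infty.
\end{equation}
By (\ref{unif}) and (\ref{diss}):
$$\|w(t)\|_2^2\leq\int_t^{t+1}\|w\|_2^2+2\|w\|_2\|w_t\|_2\dd\tau\to0.$$
Consequently $\eta_t\to0$ in $H^{-1/2}$. Since $\eta_t$ is bounded in
$H^{3/2}$, it tends to $0$ in $H^1$, and hence uniformly.

\medskip

{\bf 2.} Let $\omega_0$ be Lipschitz. By Lemma \ref{lemeu}, $\omega$ is
uniformly H\"older continuous on bounded time intervals. The last bound in
Lemma \ref{lembs} then shows that $L(t)=\int_0^t\|\nabla v\|_\infty\dd\tau$
is finite. Hence
$\|\nabla\omega(t)\|_\infty\leq C\|\nabla\omega_0\|_\infty e^{CL(t)}$.
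Averaging $\nabla v$ over balls of radius $e^{-r}$ and using Lemma
\ref{lembs} again, we get:
\begin{equation*}
\begin{split}
\|\nabla v\|_\infty&\leq C\|\nabla v\|_r+Ce^{-r/3}\|v\|_{C^{1,1/3}}\\
&\leq Cr+Ce^{-r/3}\big(e^{CL}+\|\eta_t\|_{H^{5/2}}\big).
\end{split}
\end{equation*}
The choice $r=2+3CL$ gives $L'\leq C(1+L+\|\eta_t\|_{H^{5/2}})$. By
(\ref{unif}) and Gronwall's inequality, $L(t)\leq Ce^{Ct}$. This proves
(ii).

\medskip

{\bf 3.} In (iii), $\|v-v_*\|_\infty$ is small for all times, by
interpolation between $L^2$ and $W^{1,4}$. We may assume that the two arcs
are simple and meet the boundary only at their endpoints. Transport them
by the flow, and lift them to $x\in\R$. Their $2\pi$-translates are
disjoint, each of them separates the layer, and the two families
alternate.

The lower endpoints move with horizontal speed close to $U(-h_-)$, and the
upper ones with horizontal speed close to $U(0)$. So there is $c_0>0$ such
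that, at the time $t$, at least $c_0t-C$ consecutive arcs have their
endpoints on opposite sides of $\{x=0\}$. The vertical segment $\{x=0\}$
crosses all of them in order. The variation of $\omega(t)$ along this
segment is therefore at least $(b-a)(c_0t-C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2} (ii)]
{\bf 1.} Now $\omega_*$ is constant, and we take $\Gamma(s)=\omega_*s$.
Write $|\eta|_*=\|\eta\|_{C^{2,1/3}}$. For small $|\eta|_*$, let $v^\eta$
be the field in Lemma \ref{lembs} with $\omega=\omega_*$, $c=c_*$ and
$\nu=0$. We claim that:
\begin{equation}\label{close}
\|v^\eta-\nabla^\perp\zeta_\eta\|_{C^{1,1/3}}\leq C|\eta|_*^2.
\end{equation}
By the construction in the Appendix, $\zeta_\eta=\Psi_*-\xi$, where
$\xi\circ\Phi$ is harmonic, equals $\Psi_*(\eta)$ on $\Sigma$ and vanishes
on the bottom. Both $\xi\circ\Phi$ and $\Phi-\mathrm{id}$ are $O(|\eta|_*)$
in $C^{2,1/3}$. The field in (\ref{close}) is tangent to the boundary. Its
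vorticity $\Delta\xi$ is $O(|\eta|_*^2)$ in $C^{1/3}$. Its circulation is
a multiple of $\int_\T\Psi_*(\eta)=O(|\eta|_*^2)$. Thus (\ref{close})
follows from Lemma \ref{lembs}.

Choose $k$ with $m_k<0$, and take $\eta_0=\tau\cos kx$, $u_0=0$ and
$v_0=v^{\eta_0}$. These data satisfy (\ref{size}) with a fixed $M$, and
$\cD_0\to0$ as $\tau\to0$. By (\ref{dual}), (\ref{close}) and
(\ref{second}):
\begin{equation}\label{below}
E(0)-E_*=\frac\pi2m_k\tau^2+O(\tau^3)<0
\end{equation}
for small $\tau>0$. Fix a small $\epsilon$ in Theorem \ref{thc},
independent of $\tau$. By (\ref{dD}), it suffices to show that
$T_*<\infty$, as we may then take $\epsilon_1=\epsilon/C_1$.

\medskip

{\bf 2.} Suppose that $T_*=\infty$. By Step 1 of the previous proof,
$u\to0$ in $L^2$ and $\eta_t\to0$ in $H^1$. By (\ref{unif}), there are
$t_n\to\infty$ and $\bar\eta$ such that $\eta\to\bar\eta$ in $C^{2,1/3}$,
uniformly on $[t_n,t_n+1]$. The fields $v\circ\Phi$ are bounded in
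$W^{1,4}$, and $v$ has vorticity $\omega_*$ and circulation $c_*$. By
compactness and the uniqueness in Lemma \ref{lembs}, $v\to v^{\bar\eta}$
uniformly on these intervals, in the flattened coordinates.

For a smooth divergence free field $\phi$, compactly supported in the open
channel, (\ref{main}) implies:
\begin{equation*}
\begin{split}
\ddt\Big(\rho_+\int_{\Omega_+^\eta}u\cdot\phi
+\rho_-\int_{\Omega_-^\eta}v\cdot\phi\Big)
={}&\int_{\Omega_+^\eta}(\rho_+u\otimes u-2\mu\DD u):\nabla\phi\\
&+\rho_-\int_{\Omega_-^\eta}v\otimes v:\nabla\phi
+\int_\T(\sigma\kappa-G\eta)\,\phi\cdot N.
\end{split}
\end{equation*}
Integrate over $[t_n,t_n+1]$, use (\ref{diss}), and let $n\to\infty$. We
find that the last line vanishes for $(\bar\eta,v^{\bar\eta})$. If $\Psi$
is the stream function of $v^{\bar\eta}$, then
$v^{\bar\eta}\cdot\nabla v^{\bar\eta}=\nabla(\frac12|v^{\bar\eta}|^2-\omega_*\Psi)$,
and $\Psi$ is constant on $S^{\bar\eta}$. Since $\phi\cdot N$ may be any
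smooth function of mean zero, we obtain:
$$\sigma\kappa(\bar\eta)-G\bar\eta-\frac{\rho_-}2|v^{\bar\eta}|^2
=\mathrm{const}\quad\mbox{on }S^{\bar\eta}.$$

By (\ref{close}), up to an error $O(|\bar\eta|_*^2)$ in $C^{1/3}$, we have
on $S^{\bar\eta}$:
$$\frac12|v^{\bar\eta}|^2=\frac12U(0)^2+\sum_{k\neq0}
\big(U(0)U'(0)-U(0)^2\varphi_k'(0)\big)\hat{\bar\eta}(k)e^{ikx}.$$
Thus the Fourier multiplier $m$ with symbol $m_k$ satisfies
$\|m\bar\eta\|_{C^{1/3}}\leq C|\bar\eta|_*^2$. On functions of mean zero,
$m:C^{2,1/3}\to C^{1/3}$ is an injective compact perturbation of the
isomorphism $-\sigma\partial_x^2$, so it is invertible. Hence
$|\bar\eta|_*\leq C|\bar\eta|_*^2$, and for small $\epsilon$ this forces
$\bar\eta=0$. But then $E(t_n)\to E_*$, which contradicts (\ref{energy})
and (\ref{below}).
\end{proof}

\section{Appendix: Proof of Proposition \ref{prop}.}

By the maximum principle, $0\leq\varphi_k\leq1$. Moreover:
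$$\varphi_k'(0)=\int_{-h_-}^0(\varphi_k')^2
+\big(k^2+\gamma'(\Psi_*)\big)\varphi_k^2\dd z,$$
and $\varphi_k$ minimises this integral under its boundary conditions.
Comparison with $\chi_0(z)e^{|k|z}$ gives
$0\leq\varphi'_k(0)\leq C\langle k\rangle$.

Let $b=\Psi_*(\eta)$, so that
$\|b+U(0)\eta\|_{H^1}\leq C\|\eta\|_{H^1}^2$. Define:
$$\xi\circ\Phi=\sum_k\hat b(k)\varphi_k(z)e^{ikx},\qquad
\zeta_\eta=\Psi_*-\xi.$$
The boundary conditions hold. We also have
$\|\xi\|_{H^1}\leq C\|b\|_{H^{1/2}}$ and
$\|\xi\|_\infty\leq\sum_k|\hat b(k)|$, and both are at most
$C\|\eta\|_{H^1}$.

Below, $\simeq$ denotes equality up to
$O(\|\eta\|_{H^2}\|\eta\|_{H^1}^2)$. Put
$e(y)=\frac12U^2+\Gamma(\Psi_*)$. Taylor's formula gives:
$$I(\eta)\simeq\int_{\Omega_-^\eta}e
-\int_{\Omega_-^\eta}\big(\nabla\Psi_*\cdot\nabla\xi+\gamma(\Psi_*)\xi\big)
+\frac12\int_{\Omega_-^\eta}\big(|\nabla\xi|^2+\gamma'(\Psi_*)\xi^2\big).$$
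By (\ref{arnold}), $e'=2UU'$. Since $\eta$ has mean zero, the first
integral satisfies:
$$\int_{\Omega_-^\eta}e\simeq I(0)+U(0)U'(0)\int_\T\eta^2.$$
Since $\Delta\Psi_*=\gamma(\Psi_*)$, the second integral reduces to a
boundary term:
$$\int_\T\Psi_*(\eta)\Psi_*'(\eta)\dd x\simeq\frac32U(0)U'(0)\int_\T\eta^2.$$
In the third integral we change variables by $\Phi$. This perturbs the
coefficients by $O(\|\eta\|_{H^2})$ in $L^\infty$, and so:
$$\frac12\int_{\Omega_-^\eta}\big(|\nabla\xi|^2+\gamma'(\Psi_*)\xi^2\big)
\simeq\pi\sum_k\varphi_k'(0)|\hat b(k)|^2
\simeq\pi U(0)^2\sum_{k\neq0}\varphi_k'(0)|\hat\eta(k)|^2.$$
Altogether:
$$I(\eta)-I(0)\simeq\pi\sum_{k\neq0}
\big(U(0)^2\varphi_k'(0)-U(0)U'(0)\big)|\hat\eta(k)|^2.$$
As $\cP(\eta)\simeq\pi\sum_{k\neq0}(\sigma k^2+G)|\hat\eta(k)|^2$, we
obtain (\ref{second}). \qed

\end{document}
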